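\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathfrak f}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}

\begin{document}
\title{Critical asymptotics for the free energy of directed polymers
in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the directed polymer on $\Z^d$, $d\ge3$, in an i.i.d.\ environment
with finite exponential moments. We prove that its free energy $\f$ has a
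stretched exponential singularity at the critical point: for small $u>0$,
\[
\exp\big(-Cu^{-2}\log(1/u)\big)\le|\f(\beta_c+u)|\le\exp\big(-cu^{-1/d}\big).
\]
The proof combines a hypercontractive inequality, which exchanges the order of
a moment for the strength of the disorder, with a polylogarithmic bound on the
point-to-point partition functions at criticality. We also show that the
integrability threshold $p^*(\beta)$ of the partition function is strictly
decreasing, and that it approaches its critical value $1+2/d$ at a polynomial
rate.
\end{abstract}

\section{Introduction}

Let $d\ge3$ and let $\{\omega_{n,x},\,n\ge1,\,x\in\Z^d\}$ be i.i.d.\
non-constant random variables on a probability space $(\Omega,\mathcal F,\P)$,
with $\lambda(\beta):=\log\E e^{\beta\omega}<\infty$ for all $\beta\in\R$.
For $\beta\ge0$ put
\[
\xi_{n,x}=e^{\beta\omega_{n,x}-\lambda(\beta)},\qquad
\eta_{n,x}=\xi_{n,x}-1,\qquad \sigma^2(\beta)=\E\eta^2 .
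\]
Let $P$ be the transition operator of the simple random walk on $\Z^d$. The
point-to-point partition function of the directed polymer solves the discrete
parabolic Anderson model
\begin{equation}\label{pam}
Z_n(x)=\xi_{n,x}\,(PZ_{n-1})(x),\qquad Z_0=\delta_0 .
\end{equation}
Its total mass $W_n=\sum_xZ_n(x)$ is a martingale of mean one. The free energy,
the critical point and the integrability threshold are
\begin{gather*}
\f(\beta)=\lim_{n\to\infty}\frac1n\E\log W_n=\sup_{n\ge1}\frac1n\E\log W_n,
\qquad \beta_c=\sup\{\beta\ge0:\f(\beta)=0\},\\
p^*(\beta)=\sup\Big\{p\ge1:\ \sup_n\E W_n^p<\infty\Big\}.
\end{gather*}
The function $\f$ is continuous and non-increasing, with $\f(0)=0$; see
\cite{CY,Comets}. We assume throughout that there is a transition, that is,
$\beta_c<\infty$. This holds, for example, if $\omega$ is unbounded from above.

Three known results form our starting point.
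\begin{enumerate}
\item[(i)] The critical point lies strictly outside the $L^2$ region
\cite{BGH,BS10,BT,BS11}. With $g=\sum_{k\ge1}P^{2k}\delta_0$, this means that
\begin{equation}\label{L2}
\sigma^2(\beta_c)\,g(0)>1 .
\end{equation}
\item[(ii)] Junk and Lacoin proved that $W_n$ has a positive limit exactly when
$\beta\le\beta_c$, and that
\begin{equation}\label{JL}
p^*(\beta_c)=p_c:=1+\frac2d .
\end{equation}
See \cite{JL1} for environments bounded from above, and \cite{JL3} for the
general case.
\item[(iii)] Lacoin \cite{Lac} proved that the transition is of infinite order:
$|\f(\beta_c+u)|=o(u^k)$ as $u\downarrow0$, for every $k$.
\end{enumerate}

Statement (iii) leaves open the nature of the singularity. It is compatible
with a decay as slow as $u^{\log\log(1/u)}$, and with one as fast as
$\exp(-e^{1/u})$. Our main result shows that the singularity is of stretched
exponential type, as in the Berezinskii--Kosterlitz--Thouless transition.

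\begin{theorem}\label{main}
There are constants $c,C,u_0>0$, depending only on $d$ and the law of $\omega$,
such that for $0<u\le u_0$,
\[
\exp\Big(-\frac{C}{u^{2}}\log\frac1u\Big)\ \le\ -\f(\beta_c+u)\ \le\
\exp\Big(-\frac{c}{u^{1/d}}\Big).
\]
In particular, $\log\log\big(1/|\f(\beta_c+u)|\big)$ is of exact order
$\log(1/u)$.
\end{theorem}

The same estimates describe the other side of the transition.

\begin{theorem}\label{second}
If $0<\beta'<\beta\le\beta_c$ and $p^*(\beta)<\infty$, then
$p^*(\beta')>p^*(\beta)$. Moreover, there are $c,C,u_0>0$ such that for
$0<u\le u_0$,
\[
cu\ \le\ p^*(\beta_c-u)-\Big(1+\frac2d\Big)\ \le\ Cu^{1/d}\log\frac1u .
\]
\end{theorem}

We do not identify the power of $u$ in either theorem. The analogy with the
Derrida--Retaux model suggests the value $1/2$ in both, and this remains open.

There are three reasons to be interested in these asymptotics.
\begin{enumerate}
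\item[(i)] The free energy measures localization. Up to constants,
$|\f(\beta)|$ is the time average of the probability that two polymers in the
same environment have the same endpoint \cite{CH02,CSY}. Theorem \ref{main}
thus says how fast localization sets in.
\item[(ii)] In low dimensions $\beta_c=0$, and the corresponding question is
well understood. For an environment of variance one, $|\f(\beta)|$ is of order
$\beta^4$ if $d=1$, and $\log|\f(\beta)|\sim-\pi/\beta^2$ if $d=2$; see
\cite{Lac10,Nak,BL,BN}. There the relevant scale can be read off from the
second moment. By \eqref{L2}, this is impossible for $d\ge3$.
\item[(iii)] Derrida and Retaux \cite{DR} predicted a stretched exponential
singularity for a hierarchical model of depinning with strong disorder, and it
was proved in \cite{CDDHLS} by means of an exact recursion. Theorem \ref{main}
exhibits this type of singularity in a lattice model whose critical point is
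not explicit.
\end{enumerate}

The weak disorder phase was discovered in \cite{IS,Bol} by second moment
computations. Its study through $p^*$ was initiated by Junk \cite{J22,J23}, and
in \cite{JL2} the number $p^*$ is identified as the tail exponent of
$\sup_nW_n$. Very recently, Junk and Lacoin \cite{JL4} used a recursive argument
to obtain $L^p$ bounds on the normalized point-to-point partition function, and
a local limit theorem, in the whole weak disorder phase. To our knowledge,
(iii) is the best previous upper bound on $|\f(\beta_c+u)|$, and no
quantitative lower bound was available.

Our approach starts from an idea of Chen, Hu, Song and Song \cite{CHSS}, who
built on L\^e \cite{Le}. For the parabolic Anderson model with Gaussian noise,
the Ornstein--Uhlenbeck semigroup acts by weakening the noise. Hypercontractivity
therefore compares moment Lyapunov exponents of different real orders at
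different couplings. In \cite{CHSS} this transfers asymptotics from the second
moment to higher moments. We extend the comparison to arbitrary environments
and use it to cross the order $p_c$: exponential growth of the moment of order
$p_c+2\e$ at $\beta_c$ forces exponential growth of the moment of order
$p_c-\e$ at $\beta_c+C\e$. A quantitative form of the argument of \cite{JL1}
then bounds $|\f|$ from below. To carry this out we must know how fast the
moments grow at $\beta_c$. This is supplied by our main new estimate,
Proposition \ref{p2p}, which bounds the point-to-point moments by a fixed power
of $\E W_N^p$, uniformly for $p$ near $p_c$. The same estimate yields the upper
bound.

We use the following notation. For $m\le n$, let $K_{m,n}$ be the random linear
map that sends data at time $m$ to the solution of \eqref{pam} at time $n$.
Norms $\|\cdot\|_p$ are taken over $\Z^d$. Put
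\begin{gather*}
Y_t=PZ_{t-1},\qquad S_N^2=\sum_{t=1}^N\|Y_t\|_2^2,\qquad
W_N^*=\max_{0\le t\le N}W_t,\qquad Z_N^*=\max_{0\le t\le N}\|Z_t\|_\infty,\\
G_n=\E W_n^p,\qquad v_n=\E\|Z_n\|_p^p,\qquad \chi_N=\sum_{n=0}^Nv_n,\qquad
\gamma=\frac{d(p-1)}2 .
\end{gather*}
We write $G_n(p,\beta)$ and $\chi_N(p,\beta)$ when the parameters matter. Note
that $\gamma=1$ when $p=p_c$. The sequence $G_n$ is non-decreasing and
submultiplicative (Lemma \ref{basic}), so the moment Lyapunov exponent
\begin{equation}\label{lyap}
\Lambda(p,\beta)=\lim_{n\to\infty}\frac1n\log G_n(p,\beta)
=\inf_{n\ge1}\frac1n\log G_n(p,\beta)\ge0
\end{equation}
exists. By \eqref{L2} we can fix a compact interval $I\subset(0,\infty)$, with
$\beta_c$ in its interior, on which $\sigma^2(\beta)g(0)>1$. Let
$\cP=[1+\frac1d,1+\frac5{2d}]\subset(1,2)$. Unless stated otherwise, the
constants $c,C$ and the meaning of ``small'' depend only on $d$, $I$ and the law
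of $\omega$. In particular, they are uniform in $\beta\in I$ and $p\in\cP$.

Section 2 compares moments at different temperatures. Section 3 contains the
point-to-point estimate, and Section 4 relates $G_N$ to $\Lambda$. The lower
bounds of both theorems are proved in Section 5, and the upper bounds in
Section 6. Standard martingale inequalities and some elementary moment bounds
are collected in the Appendix.

\section{Moment bounds by comparison of temperatures}

Call $F$ a \emph{positive polynomial} if it is a polynomial in finitely many of
the variables $\xi_z$, $z=(n,x)$, has non-negative coefficients, and has degree
at most one in each variable. Examples are $W_n$ and $Z_n(x)$. We write
$F^\beta$ for its value at inverse temperature $\beta$.

If $\omega$ is standard Gaussian and $\beta'\le\beta$, Mehler's formula shows
that $F^{\beta'}$ is the image of $F^\beta$ under the Ornstein--Uhlenbeck
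semigroup at time $\log(\beta/\beta')$. Hence
$\|F^{\beta'}\|_{L^q}\le\|F^\beta\|_{L^p}$ whenever
$(q-1)\beta'^2\le(p-1)\beta^2$. This is the mechanism of
\cite[Section 6]{CHSS}. For a general environment we follow the classical route
of Bonami and Gross \cite{Bon,Gross}: we differentiate in one variable, and then
tensorize.

\begin{proposition}\label{hyper}
Let $I'\subset(0,\infty)$ and $\cP'\subset(1,\infty)$ be compact intervals.
There is $c_0=c_0(I',\cP')>0$ such that, if $\beta',\beta\in I'$,
$p,q\in\cP'$ and $0\le q-p\le c_0(\beta-\beta')$, then
\[
\|F^{\beta'}\|_{L^q(\P)}\le\|F^\beta\|_{L^p(\P)}
\]
for every positive polynomial $F$. In particular,
$\Lambda(q,\beta')/q\le\Lambda(p,\beta)/p$.
\end{proposition}

\begin{proof}
Suppose first that $F$ depends on one variable. By homogeneity we may take
$F=1+s\eta$ with $s\in(0,1]$. Let $\mathrm{Cov}_\beta$ denote covariance under
the probability measure $\xi\,d\P$. Since
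$\partial_\beta\xi=(\omega-\lambda'(\beta))\xi$,
\[
\partial_\beta\E F^p=ps^2\,
\mathrm{Cov}_\beta\Big(\frac{(1+s\eta)^{p-1}-1}{s},\ \omega\Big).
\]
The first argument of the covariance extends continuously to $s=0$, with value
$(p-1)\eta$. For every $s\in[0,1]$ it is a strictly increasing function of
$\omega$, and it is dominated by a fixed polynomial in $\xi$. So the covariance
is positive and continuous on $[0,1]\times\cP'\times I'$. As $1\le\E F^p\le C$,
we obtain
\[
\partial_\beta\log\|F\|_{L^p}\ge cs^2 ,
\]
with constants depending on $I'$ and $\cP'$. On the other hand,
$\log x\le x-1$ gives
\[
\partial_p\log\|F\|_{L^p}
=\frac{\E[F^p\log(F^p/\E F^p)]}{p^2\,\E F^p}
\le\mathrm{Var}(F^p)\le\E(F^p-1)^2\le Cs^2 .
\]
With $c_0=c/C$, the norm is therefore non-decreasing along the segment from
$(q,\beta')$ to $(p,\beta)$.

For $k$ variables we use induction. Write $\xi'$ and $\xi$ for the variables at
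$\beta'$ and $\beta$. If some variables are frozen at non-negative values, $F$
remains a positive polynomial in the others. The one-variable case, Minkowski's
integral inequality (as $q\ge p$) and the induction hypothesis give
\begin{align*}
\|F(\xi')\|_{L^q}
&\le\big\|\,\|F(\xi'_{<k},\xi_k)\|_{L^p(\xi_k)}\big\|_{L^q(\xi'_{<k})}\\
&\le\big\|\,\|F(\xi'_{<k},\xi_k)\|_{L^q(\xi'_{<k})}\big\|_{L^p(\xi_k)}
\le\|F(\xi)\|_{L^p}.\qedhere
\end{align*}
\end{proof}

The next result goes in the opposite direction. The idea that point-to-point
moments control the effect of raising $\beta$ comes from \cite{J23,Lac}. We
express it as a differential inequality of the type used by Aizenman and Newman
\cite{AN}.

\begin{proposition}\label{riccati}
There is $c_1>0$ such that, if $p\in\cP$, $N\ge1$, $\beta,\beta+u\in I$ and
$0\le u\le c_1/\chi_N(p,\beta)$, then
$G_N(p,\beta+u)\le e\,G_N(p,\beta)$.
\end{proposition}

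\begin{proof}
Write a positive polynomial as $F=a_z+b_z\xi_z$, where $a_z,b_z\ge0$ are
independent of $\xi_z$. We have $\E\,\partial_\beta\xi_z=0$ and
$0\le F^{p-1}-a_z^{p-1}\le(b_z\xi_z)^{p-1}$. Therefore
\[
\partial_\beta\E F^p
=p\sum_z\E\big[(F^{p-1}-a_z^{p-1})\,b_z\,\partial_\beta\xi_z\big]
\le C\sum_z\E b_z^p .
\]
For $F=Z_n(x)$ and $z=(t,y)$, we have $b_z=Y_t(y)\,(K_{t,n}\delta_y)(x)$. For
$F=W_N$, we have $b_z=Y_t(y)\|K_{t,N}\delta_y\|_1$. In both cases the two
factors are independent, and $\E\|Y_t\|_p^p\le v_t$. Thus
$\partial_\beta v_n\le C\sum_{t=1}^nv_tv_{n-t}$, and
\[
\partial_\beta\chi_N\le C\chi_N^2,\qquad
\partial_\beta G_N\le C\chi_NG_N .
\]
Take $c_1=1/(2C)$. The first inequality shows that
$\chi_N\le2\chi_N(p,\beta)$ on $[\beta,\beta+u]$. The second then gives the
claim.
\end{proof}

\section{Point-to-point moments near the critical order}

Since $Z_s(y)=Y_s(y)+\eta_{s,y}Y_s(y)$, we have Duhamel's formula
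\begin{equation}\label{duhamel}
Z_{t+b}=P^bZ_t+\sum_{s=t+1}^{t+b}\sum_y\eta_{s,y}Y_s(y)\,P^{t+b-s}\delta_y .
\end{equation}
It allows us to remove the disorder from a time interval of length $b$.

\begin{lemma}\label{gap}
Let $n=t+b+m$, with integers $t,b\ge0$ and $m\ge1$. Then
\[
v_n\le CG_m\,\E\|P^bZ_t\|_p^p+Cv_m\sum_{s=t+1}^{t+b}v_s .
\]
\end{lemma}

\begin{proof}
Apply $K=K_{t+b,n}$ to \eqref{duhamel} and evaluate at $x$. Conditionally on
$K$, the double sum is a sum of martingale differences for the lexicographic
order of $(s,y)$. Applying \eqref{vBE} and summing over $x$, we get
\[
v_n\le\E\|KP^bZ_t\|_p^p
+2\,\E|\eta|^p\sum_{s,y}\E[Y_s(y)^p]\;\E\|KP^{t+b-s}\delta_y\|_p^p .
\]
Now use Lemma \ref{basic}(ii) for the first term and Lemma \ref{basic}(i) for
the second.
\end{proof}

Since $\|P^b\delta_0\|_\infty\le Cb^{-d/2}$, we have the immediate bound
\begin{equation}\label{trivial}
\E\|P^bZ_t\|_p^p\le CG_t\,b^{-\gamma}\qquad(b\ge1).
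\end{equation}
At $\gamma=1$ it does not suffice to close the recursion in Lemma \ref{gap}. We
shall gain a power of $b/n$ by averaging over the position $t$ of the interval.

\begin{proposition}\label{p2p}
Let $\beta\in I$, $p\in\cP$, $N\ge2$ and $\theta=\max(1,N^{1-\gamma})$. Then
\[
\chi_N+\max_{1\le n\le N}nv_n\le C\Big((\log N)^3+(\theta G_N^2)^{1/(p-1)}\Big).
\]
\end{proposition}

\begin{proof}
Let $n_j=(4/3)^j$, let $J$ be the largest $j$ with $n_j\le N$, and put
\[
y_j=\max\{nv_n:\ n_j\le n<n_{j+1},\ n\le N\},\qquad 0\le j\le J,
\]
with $\max\emptyset=0$. It suffices to bound $\sum_jy_j$. For $j\le8$ we have
$y_j\le C$. From now on $9\le j\le J$, so that $n_j\ge12$.

\medskip\noindent{\bf Step 1.} We choose the length of the interval.
Let $T_j$ be the set of integers in $[n_j/2,2n_j/3]$. It has at least $n_j/12$
elements. Let $\bar y_j=y_{j-7}+\dots+y_{j-1}$. If $n_j\le n<n_{j+1}$,
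$t\in T_j$ and $0\le b\le n_j/6$, then the indices $m$ and $s$ in
Lemma \ref{gap} lie in $[n_j/6,n_j)\subset[n_{j-7},n_j)$. So $v_m$ and $v_s$
are at most $6\bar y_j/n_j$. Averaging over $t$ gives
\begin{equation}\label{rec}
y_j\le CG_N\sum_{t\in T_j}\E\|P^bZ_t\|_p^p+C_1\frac b{n_j}\,\bar y_j^2,
\end{equation}
with constants independent of $b$. We take $b=b_j$, where
\[
b_j=\lfloor n_j/B_j\rfloor,\qquad B_j=14C_1\bar y_j+6J^2 .
\]
These numbers are deterministic, and $b_j=0$ is allowed. The last term of
\eqref{rec} is then at most $\bar y_j/14$.

\medskip\noindent{\bf Step 2.} We prove an $\ell^2$ estimate for all scales at
once. Put
\[
U_j=(b_j+1)^{d/2-1}\sum_{t\in T_j}\|P^{b_j}Z_t\|_2^2 .
\]
We claim that
\begin{equation}\label{U}
\E\Big(\sum_jU_j\Big)^{p/2}\le CG_N .
\end{equation}
In the Hilbert space $\bigoplus_j\bigoplus_{t\in T_j}\ell^2(\Z^d)$, consider the
deterministic vectors
\[
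e_{s,y}=\Big((b_j+1)^{d/4-1/2}\,\mathbf 1_{\{t\ge s\}}\,
P^{b_j+t-s}\delta_y\Big)_{j,t},\qquad s\ge0,\ y\in\Z^d .
\]
By \eqref{duhamel},
\[
\sum_jU_j=\Big\|e_{0,0}+\sum_{s=1}^N\sum_y\eta_{s,y}Y_s(y)\,e_{s,y}\Big\|^2 .
\]
Since $\|P^k\delta_y\|_2^2\le C(k+1)^{-d/2}$,
\[
\|e_{s,y}\|^2\le C\sum_j(b_j+1)^{d/2-1}
\sum_{t\in T_j,\ t\ge s}(b_j+1+t-s)^{-d/2}.
\]
Each $j$ contributes at most $C$, because $d\ge3$. The terms with $n_j<s$
vanish, and boundedly many $j$ satisfy $s\le n_j\le4s$. If $n_j>4s$, then
$t-s\ge n_j/4$, and the $j$-th term is at most
\[
C\Big(\frac{b_j+1}{n_j}\Big)^{d/2-1}
\le C\Big(\frac1{B_j}+\frac1{n_j}\Big)^{1/2}\le C\big(J^{-1}+n_j^{-1/2}\big).
\]
Hence $\|e_{s,y}\|\le C$ for all $s$ and $y$. The sum over $s$ above is thus a
Hilbert space valued martingale whose predictable quadratic variation is at most
$CS_N^2$. The claim \eqref{U} follows from \eqref{lenglart} and
Lemma \ref{basic}(iv).

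\medskip\noindent{\bf Step 3.} We interpolate and sum over $j$. Let
$a_j=\E[(W_N^*)^{2-p}U_j^{p-1}]$. We use
$\|h\|_p^p\le\|h\|_1^{2-p}\|h\|_2^{2(p-1)}$, and then H\"older's inequality in
$t$. As $(d/2-1)(p-1)=(\gamma-1)+(2-p)$, this gives
\[
\sum_{t\in T_j}\E\|P^{b_j}Z_t\|_p^p
\le\Big(\frac{n_j}{b_j+1}\Big)^{2-p}(b_j+1)^{1-\gamma}a_j
\le\theta B_j^{2-p}a_j .
\]
Insert this in \eqref{rec}. Since $2-p<1$, Young's inequality yields
\[
y_j\le\frac{B_j}{392\,C_1}+C(\theta G_Na_j)^{1/(p-1)}+\frac{\bar y_j}{14}
\le\frac3{28}\,\bar y_j+CJ^2+C(\theta G_Na_j)^{1/(p-1)} .
\]
We have $\sum_{j=9}^J\bar y_j\le7\sum_{j=0}^Jy_j<\infty$. After summation, the
first term on the right can therefore be absorbed, and
\[
\sum_{j=0}^Jy_j\le CJ^3+C(\theta G_N)^{1/(p-1)}\sum_{j=9}^Ja_j^{1/(p-1)} .
\]
Finally, by Minkowski's and H\"older's inequalities, \eqref{U} and
Lemma \ref{basic}(iv),
\begin{align*}
\Big(\sum_ja_j^{1/(p-1)}\Big)^{p-1}
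&\le\E\Big[(W_N^*)^{2-p}\Big(\sum_jU_j\Big)^{p-1}\Big]\\
&\le\big(\E(W_N^*)^p\big)^{\frac{2-p}p}
\Big(\E\Big(\sum_jU_j\Big)^{p/2}\Big)^{\frac{2(p-1)}p}\le CG_N .
\end{align*}
As $J\le C\log N$, the proposition follows.
\end{proof}

Above the critical order, this gives a finite-volume criterion for boundedness
of the moments. Put
\begin{equation}\label{Ne}
N_\e=\lceil\e^{-14/\e}\rceil .
\end{equation}

\begin{proposition}\label{criterion}
Let $\e>0$ be small, $p=p_c+\e$ and $\beta\in I$. If
$G_{N_\e}(p,\beta)\le\e^{-2}$, then $\sum_nv_n<\infty$ and
$\sup_nG_n(p,\beta)<\infty$.
\end{proposition}

\begin{proof}
Write $N=N_\e$ and $\delta=\gamma-1=d\e/2$, so that $N^\delta\ge\e^{-7d}$. Here
$\theta=1$ and $1/(p-1)\le d/2$. By Proposition \ref{p2p}, there is a number
$X=C\e^{-2d}\ge G_N$ such that $nv_n\le X$ for $1\le n\le N$. We prove by
induction that
\begin{equation}\label{decay}
v_n\le XN^\delta n^{-\gamma}\qquad\text{for all }n\ge1 .
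\end{equation}
This holds for $n\le N$. Let $n>N$, and assume it for all smaller indices. By
Lemma \ref{basic}(iii),
\begin{equation}\label{Gbd}
G_{n-1}\le G_N+CXN^\delta\sum_{t>N}t^{-1-\delta}\le CX/\delta .
\end{equation}
Let $A\ge4$ be a constant to be chosen. Apply Lemma \ref{gap} with
$t=\lfloor n/2\rfloor$ and $b=\lfloor n/(AX)\rfloor$. For $\e$ small we have
$n/(2AX)\le b\le n/4$, so the indices $m,s$ lie in $[n/4,n)$. By
\eqref{trivial},
\[
v_n\le C\Big(\frac X\delta\Big)^2\Big(\frac{AX}n\Big)^\gamma
+C\frac n{AX}\big(XN^\delta n^{-\gamma}\big)^2
\le XN^\delta n^{-\gamma}\Big(\frac{CA^2X^3}{\delta^2N^\delta}+\frac CA\Big).
\]
Fix $A$ so that $C/A\le1/2$. The other term in the last bracket is at most
$CA^2\e^{d-2}$, which is below $1/2$ for small $\e$. This proves \eqref{decay},
and hence \eqref{Gbd}, for all $n$.
\end{proof}

\section{A maximal inequality}

Outside the $L^2$ region, the total mass can become large only if the mass at a
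single site does. The following lemma is a moment version of this principle,
which is central to \cite{JL1,JL2}. The quadratic form in its proof goes back to
Carmona and Hu \cite{CH06} and Yoshida \cite{Yos}. We give the proof because we
need a finite time horizon and uniform constants.

\begin{lemma}\label{loc}
For $\beta\in I$, $p\in\cP$ and $N\ge1$, we have $G_N\le C\,\E(Z_N^*)^p$.
\end{lemma}

\begin{proof}
Let $Q(h)=\langle h,g*h\rangle$ and
$D=\max_{0\le t\le N}\|g*Z_t\|_\infty\ge g(0)$. The definition of $g$ gives
$Q(Y_t)=Q(Z_{t-1})-\|Y_t\|_2^2$. Expanding $Q(Z_t)$, we obtain
\[
Q(Z_N)=Q(\delta_0)+\big(\sigma^2g(0)-1\big)S_N^2+M_N ,
\]
where $M$ is the martingale with $M_0=0$ and increments
\[
2\sum_x\eta_{t,x}Y_t(x)\,(g*Y_t)(x)
+\sum_{x,y}g(x-y)Y_t(x)Y_t(y)
\big(\eta_{t,x}\eta_{t,y}-\sigma^2\mathbf 1_{\{x=y\}}\big).
\]
The conditional variance of this increment is at most
\[
C\sum_xY_t(x)^2\Big((g*Y_t)(x)^2+\sum_yg(x-y)^2Y_t(y)^2\Big)
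\le C\|Y_t\|_2^2\,\|g*Y_t\|_\infty^2 .
\]
Since $g*Y_t=P(g*Z_{t-1})$, it follows that
$\langle M\rangle_N\le CS_N^2D^2$. By the choice of $I$, we also have
$S_N^2\le C(W_N^*D+|M_N|)$. Now Lemma \ref{basic}(iv), \eqref{lenglart} with
exponent $p/2$, and the Cauchy--Schwarz inequality give
\[
G_N\le C(1+\E S_N^p)\le C\Big(1+\E(W_N^*D)^{p/2}+\E(S_ND)^{p/2}\Big)
\le C\,G_N^{1/2}(\E D^p)^{1/2}.
\]
Thus $G_N\le C\,\E D^p$. As $g$ vanishes at infinity, for each $\rho>0$ there is
$C_\rho$ such that $D\le\rho W_N^*+C_\rho Z_N^*$. Since
$\E(W_N^*)^p\le CG_N$, a small enough $\rho$ gives the result.
\end{proof}

\begin{proposition}\label{maximal}
For $\beta\in I$, $p\in\cP$, $p<q\le2$ and $N\ge1$,
\[
G_N(p,\beta)\le\frac C{q-p}\,e^{N\Lambda(q,\beta)} .
\]
\end{proposition}

\begin{proof}
Let $a\ge1$. At the first time when some site carries a mass larger than $a$,
discard the mass at all other sites. Repeating this procedure, we obtain from
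the strong Markov property and Doob's inequality that
\[
\P(Z_N^*>a)^k\le\P(Z_{kN}^*>a^k)\le\P(W_{kN}^*>a^k)\le a^{-kq}G_{kN}(q,\beta).
\]
Taking $k$-th roots and letting $k\to\infty$ gives
$\P(Z_N^*>a)\le a^{-q}e^{N\Lambda(q,\beta)}$. Integrate this against
$pa^{p-1}da$ and apply Lemma \ref{loc}.
\end{proof}

\begin{corollary}\label{critical}
For all small $\e>0$,
\begin{equation}\label{crit}
\sup_NG_N(p_c-\e,\beta_c)\le\frac C\e,\qquad
G_{N_\e}(p_c+\e,\beta_c)>\frac1{\e^2},\qquad
\Lambda(p_c+2\e,\beta_c)\ge\frac1{N_\e}.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{JL}, $\Lambda(p_c-\e/2,\beta_c)=0$, so Proposition \ref{maximal} gives
the first bound. The second follows from \eqref{JL} and
Proposition \ref{criterion}. Together with Proposition \ref{maximal}, it shows
that $\exp\big(N_\e\Lambda(p_c+2\e,\beta_c)\big)\ge1/(C\e)\ge e$.
\end{proof}

\section{On the lower bound}

Junk and Lacoin \cite{JL1} showed that the free energy is negative as soon as
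high peaks are frequent enough to distinguish the size-biased environment from
the original one. We follow their strategy and keep track of the scales.

\begin{proposition}\label{detect}
Let $\e>0$ be small, $\beta\in I$, and let $N\ge\e^{-2}$ be an integer. If
$\Lambda(p_c-\e,\beta)\ge1/N$, then $-\f(\beta)\ge N^{-48/\e}$.
\end{proposition}

\begin{proof}
Put $p=p_c-\e$, $n=N^2$ and $H=n^{6/\e}$. Since $\e$ is small, $N$ is large, and
\begin{equation}\label{logH}
\log H\le12\sqrt N\log N .
\end{equation}

\noindent{\bf Step 1.} We find $a\in[H,H^6]$ such that
\begin{equation}\label{peak}
\pi:=\P(W_n^*>a)>n^5a^{-p_c}.
\end{equation}
Let $\tau=\inf\{t:W_t>H\}$. By the strong Markov property and
Lemma \ref{basic}(i),
\[
G_n\le H^{p-1}+G_n\,\E[W_\tau^p;\ \tau\le n].
\]
By \eqref{lyap} and \eqref{logH}, $G_n\ge e^N\ge2H^{p-1}$. Hence
$\E[W_\tau^p;\tau\le n]\ge1/2$.

The conditional second moment of $W_t$ given the past is at most
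$(1+\sigma^2)W_{t-1}^2$. As $p\le5/3$,
\[
\E[W_\tau^p;\ \tau\le n,\ W_\tau>H^6]
\le H^{6(p-2)}\sum_{t=1}^n\E[W_t^2;\ W_{t-1}\le H]\le\frac{Cn}H<\frac14 .
\]
If \eqref{peak} failed for every $a\in[H,H^6]$, the remaining part would satisfy
\begin{align*}
\E[W_\tau^p;\ \tau\le n,\ W_\tau\le H^6]
&\le H^p\,\P(W_n^*>H)+\int_H^{H^6}pa^{p-1}\P(W_n^*>a)\,da\\
&\le n^5H^{-\e}\Big(1+\frac2\e\Big)=\frac1n\Big(1+\frac2\e\Big)<\frac14 .
\end{align*}
This is a contradiction, so \eqref{peak} holds for some $a$. By optional
stopping,
\begin{equation}\label{sb}
a\pi\le\E[W_n;\ W_n^*>a]\le1 .
\end{equation}

\noindent{\bf Step 2.} We construct an unlikely event that carries almost all of
the expectation of the partition function. Let
\[
M=\Big\lceil\frac{8n}{a\pi}\Big\rceil\le\frac{9n}{a\pi},\qquad T=Mn,\qquad
R=n\sqrt T .
\]
By \eqref{peak}, $T\le9n^{-3}a^{2/d}\le H^4$. For $0\le k<M$, call the pair
$(k,x)$ \emph{marked} if $\max_{0\le t\le n}\|K_{kn,kn+t}\delta_x\|_1>a$. This
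has probability $\pi$. Let $\cA$ be the event that, for at least $n$ values of
$k$, there is a marked pair $(k,x)$ with $|x|_\infty\le R$. The expected number
of marked pairs with $|x|_\infty\le R$ is at most
\[
M(2R+1)^d\pi\le Cn^{3d/2}M^{1+d/2}\pi
\le Cn^{2d+1}(a^{p_c}\pi)^{-d/2}\le Cn^{1-d/2}\le e^{-1}.
\]
Different values of $k$ involve independent parts of the environment. A union
bound therefore gives $\P(\cA)\le e^{-n}$.

The probability measure $W_T\,d\P$ can be sampled as follows. Run a simple
random walk $X$ from the origin. Give the variables $\omega_{t,X_t}$,
$1\le t\le T$, the tilted law $\xi\,d\P$, and give all other variables their
original law, independently. In this construction, the environments in the time
intervals $(kn,(k+1)n]$, seen from the points $(kn,X_{kn})$, are independent
with law $W_n\,d\P$. By \eqref{sb}, the number of marked pairs $(k,X_{kn})$ is
binomial with mean at least $8n$. By Chernoff's bound, it is less than $n$ with
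probability at most $e^{-n}$. The walk leaves $[-R,R]^d$ by time $T$ with
probability at most $2de^{-n^2/2}\le e^{-n}$. Consequently
$\E[W_T;\cA^c]\le2e^{-n}$.

\medskip\noindent{\bf Step 3.} We conclude by the fractional moment method of
\cite{CV}. By the Cauchy--Schwarz inequality,
\[
\E W_T^{1/2}\le\P(\cA)^{1/2}+\E[W_T;\cA^c]^{1/2}\le3e^{-n/2}.
\]
Since $T\le H^4$, \eqref{logH} gives
$\sum_x\E Z_T(x)^{1/2}\le3(2T+1)^de^{-n/2}\le e^{-1}$. Decompose $W_{kT}$
according to the positions at the times $T,2T,\dots,kT$. Subadditivity of the
square root and independence give $\E W_{kT}^{1/2}\le e^{-k}$. By Jensen's
inequality, $\f(\beta)\le-2/T\le-H^{-4}=-N^{-48/\e}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Let $c_0=c_0(I,\cP)$ and $\e=c_0u/3$. By Proposition \ref{hyper} and
\eqref{crit}, for small $u$,
\[
\Lambda(p_c-\e,\beta_c+u)\ge\frac{p_c-\e}{p_c+2\e}\,\Lambda(p_c+2\e,\beta_c)
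\ge\frac1{2N_\e}.
\]
Proposition \ref{detect} and \eqref{Ne} now give
\[
-\f(\beta_c+u)\ge(2N_\e)^{-48/\e}\ge\exp\big(-Cu^{-2}\log(1/u)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of strict monotonicity and the lower bound in
Theorem \ref{second}]
Let $0<\beta'<\beta\le\beta_c$ with $p^*(\beta)<\infty$.
Proposition \ref{hyper} with $q=p$ shows that $p^*$ is non-increasing, so
$p^*(\beta)\ge p_c$. Now apply it with $I'=[\beta',\beta]$ and
$\cP'=[1+1/d,\,p^*(\beta)+1]$, and let $p\uparrow p^*(\beta)$. We get
\[
p^*(\beta')\ge p^*(\beta)+\min\{c_0(\beta-\beta'),1\}>p^*(\beta).
\]
For $\beta=\beta_c$ and $\beta'=\beta_c-u\in I$, we may take $I'=I$, so that
$c_0$ does not depend on $u$.
\end{proof}

\section{On the upper bound}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $L$ be large, $p=p_c-1/L$ and $N=\lfloor e^L\rfloor$. By \eqref{crit},
$G_N(p,\beta_c)\le CL$. Moreover $N^{1-\gamma}\le e^{d/2}$ and
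$2/(p-1)=d+O(1/L)$. Since $d\ge3$, Proposition \ref{p2p} gives
\[
\chi_N(p,\beta_c)\le C_2L^d .
\]
Given a small $u>0$, choose $L=(c_1/(C_2u))^{1/d}$. By
Proposition \ref{riccati}, $G_N(p,\beta_c+u)\le CL$.

From now on $\beta=\beta_c+u$. H\"older's inequality gives
\[
\tfrac12\le\E[W_N;\ W_N\ge\tfrac12]\le G_N^{1/p}\,\P(W_N\ge\tfrac12)^{1-1/p}.
\]
As $1/(p-1)\le d$, we obtain $\P(W_N\ge1/2)\ge cL^{-d}$. By Lemma \ref{var},
$\mathrm{Var}(\log W_N)\le CN$. Chebyshev's inequality therefore forces
$\E\log W_N\ge-\log2-C\sqrt{NL^d}$. Hence, for large $L$,
\[
\f(\beta_c+u)\ge\frac1N\E\log W_N\ge-CL^{d/2}N^{-1/2}\ge-e^{-L/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{second}]
Let $\beta=\beta_c-u$ and $\e=Au^{1/d}\log(1/u)$, where $A$ is a large constant
and $u$ is small. Suppose that $p^*(\beta)>p_c+2\e$, and put $p=p_c+\e$. Then
$\Lambda(p_c+2\e,\beta)=0$, and Proposition \ref{maximal} gives
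$\sup_NG_N(p,\beta)\le C/\e$. By Proposition \ref{p2p},
\[
u\,\chi_{N_\e}(p,\beta)\le Cu\,\e^{-d}\log^3(1/\e)\le CA^{-d}\le c_1
\]
if $A$ is large enough. Proposition \ref{riccati} then yields
$G_{N_\e}(p,\beta_c)\le C/\e$, which contradicts the second inequality in
\eqref{crit} for small $u$. Thus $p^*(\beta_c-u)\le p_c+2\e$.
\end{proof}

\begin{remark}
The identity \eqref{JL} was not used in any of the lemmas or propositions, and
it can be recovered from them. If $p^*(\beta_c)<p_c$, then
Proposition \ref{maximal} gives $\Lambda(p_c-\e,\beta_c)>0$ for small $\e$. By
Proposition \ref{detect}, $\f(\beta_c)<0$, which is false. If
$p^*(\beta_c)>p_c$, then Propositions \ref{criterion} and \ref{riccati} show
that $W_n$ is bounded in some $L^p$, $p>1$, at some $\beta>\beta_c$. The
Chebyshev argument above then gives $\f(\beta)=0$, which is also false.
\end{remark}

\section{Appendix}

Besides the inequalities of Doob and Burkholder, we use two classical martingale
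inequalities. If $(M_k)$ is a real martingale and $1\le p\le2$, then \cite{vBE}
\begin{equation}\label{vBE}
\E|M_n|^p\le\E|M_0|^p+2\sum_{k=1}^n\E|M_k-M_{k-1}|^p .
\end{equation}
Next, let $(M_k)$ be a square integrable martingale in a Hilbert space, with
$M_0=0$ and
$\langle M\rangle_n=\sum_{k\le n}\E[\|M_k-M_{k-1}\|^2\,|\,\mathcal F_{k-1}]$.
Lenglart's domination inequality \cite{Len} gives
\begin{equation}\label{lenglart}
\E\|M_n\|^a\le\frac{4-a}{2-a}\,\E\langle M\rangle_n^{a/2},\qquad0<a<2 .
\end{equation}

\begin{lemma}\label{basic}
Statement (i) below holds for all $p\ge1$ and $\beta\ge0$. The others hold for
$p\in\cP$ and $\beta\in I$.
\begin{enumerate}
\item[(i)] For every probability vector $\mu$, we have
$\E\|K_{0,n}\mu\|_1^p\le G_n$ and $\E\|K_{0,n}\mu\|_p^p\le v_n$. Moreover,
$G_m\le G_{m+n}\le G_mG_n$.
\item[(ii)] For every $h\ge0$, we have
$\E\|K_{0,n}h\|_p^p\le CG_n\|h\|_p^p$.
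\item[(iii)] For $m\le n$, we have $G_n\le G_m+C\sum_{t=m+1}^nv_t$.
\item[(iv)] We have $\E(W_N^*)^p+\E S_N^p\le CG_N$ and
$G_N\le C(1+\E S_N^p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first two bounds follow from convexity and translation invariance.
Applying the first to $\mu=Z_m/W_m$ gives submultiplicativity. Monotonicity
holds because $W_n^p$ is a submartingale.

(ii) We may assume $n\ge1$. Let $k(x,y)=(K_{0,n}\delta_y)(x)$ and
$k(x)=\sum_yk(x,y)$. By Jensen's inequality,
\[
(K_{0,n}h)(x)^p\le k(x)^{p-1}\sum_yk(x,y)h(y)^p .
\]
The quantity $\E[k(x)^{p-1}k(x,y)]$ depends only on $x-y$. Its sum over $x$
therefore equals its sum over $y$, which is $\E k(0)^p$. By time reversal,
$k(0)$ has the law of $\xi W_{n-1}$ with independent factors. So
$\E k(0)^p\le CG_n$.

(iii) Apply \eqref{vBE} to $W_n=W_m+\sum_{t=m+1}^n\sum_y\eta_{t,y}Y_t(y)$, with
the terms in lexicographic order.

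(iv) The bound on $W_N^*$ is Doob's inequality, and the last bound follows from
\eqref{lenglart}. To bound $S_N$, list the finitely many relevant sites
$(t,y)$, $t\le N$, in lexicographic order, and let $\eta_i$ and $Y_i$ be the
corresponding variables. Choose $c>0$ such that the indicators
$\zeta_i=\mathbf 1_{\{|\eta_i|\ge c\}}$ have mean at least $c$, for all
$\beta\in I$. Put $V_k=\sum_{i\le k}Y_i^2$ and
$V_k'=\sum_{i\le k}\zeta_iY_i^2\le V_k$. By concavity,
\[
(V_k')^{p/2}-(V_{k-1}')^{p/2}\ge\zeta_k\big(V_k^{p/2}-V_{k-1}^{p/2}\big),
\]
and the two factors on the right are independent. Summing over $k$ and using
Burkholder's inequality, we obtain
\[
c\,\E S_N^p\le\E\Big(\sum_i\zeta_iY_i^2\Big)^{p/2}
\le C\,\E\Big(\sum_i\eta_i^2Y_i^2\Big)^{p/2}\le CG_N .\qedhere
\]
\end{proof}

The last lemma is standard; see \cite{CSY}.

\begin{lemma}\label{var}
For $\beta\in I$ and $N\ge1$, we have $\mathrm{Var}(\log W_N)\le CN$.
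\end{lemma}

\begin{proof}
Let $W_N^{(t)}$ be obtained from $W_N$ by replacing all the variables
$\xi_{t,x}$, $x\in\Z^d$, by $1$. Then $W_N/W_N^{(t)}=\sum_x\mu(x)\xi_{t,x}$,
where $\mu$ is a probability vector independent of these variables. Since
$(\log r)^2\le r+1/r$, Jensen's inequality gives
$\E\big(\log W_N-\log W_N^{(t)}\big)^2\le1+\E\xi^{-1}$. Now apply the
Efron--Stein inequality to the $N$ time layers.
\end{proof}

\end{document}
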